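\documentclass{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}
\newenvironment{enumeratea}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}

\newtheorem*{maintheorem}{Main theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\hZ{\widehat{\mathbb{Z}}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cW{\mathcal{W}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\sym}{Sym}
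\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The fundamental gerbe of the moduli space of curves]{Unit roots and the fundamental gerbe\\of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every constructible subset of the moduli space of curves in characteristic~$p$ is cut out by counting $p$-adic units among the Frobenius eigenvalues of local systems defined on the whole space. We deduce that over a finite field the moduli spaces of curves with level structure, and all their smooth subvarieties, are anabelian: two of them with the same \'etale homotopy type have isomorphic perfections. We also give an application to the section conjecture over global function fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth geometrically connected variety over a finite field $k$, and let $\Pi_S$ be its \'etale fundamental gerbe, in the sense of Borne and Vistoli \cite{BV}. When $S$ is a hyperbolic curve, the work of Tamagawa \cite{Tam1} and Mochizuki \cite{Moc} gives the following.

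\begin{enumeratea}
\item For each finite extension $k'$ of $k$, the functor $S(k') \to \Pi_S(k')$ is injective on isomorphism classes, and its image can be read off from the cohomology of the finite \'etale covers of $S$.
\item The gerbe $\Pi_S$ determines $S$ up to a Frobenius twist.
\end{enumeratea}

Grothendieck expected moduli spaces of curves to be anabelian too \cite{Gro}. In this paper we prove a form of this over finite fields, in every genus $g \geq 2$ and every characteristic, for the moduli spaces and for all their smooth subvarieties.

The difficulty is that $\Pi_S$ only knows about objects which are unramified on $S$, while rational functions are detected by ramified covers. We get around it by reducing Frobenius eigenvalues modulo~$p$. If $V$ is a lisse $\ell$-adic sheaf whose Frobenius eigenvalues are algebraic integers, its \emph{unit rank} at a closed point is the number of eigenvalues that are units at a fixed place above~$p$. For instance, the first cohomology of a family of curves has as unit rank the $p$-rank of the fibers. The unit rank can jump although $V$ is lisse, and we show that on the moduli space these jumps account for all subvarieties.

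Denote by $M_{g,n}[r]$ the moduli scheme over $k$ of smooth $n$-pointed curves of genus $g$ with a level~$r$ structure, where $g \geq 2$, $n \geq 0$, and $r \geq 3$ is prime to $p$. We say that an equivalence $\Pi_{S'} \simeq \Pi_S$ \emph{matches points} if it carries the essential image of $S'(k')$ onto that of $S(k')$ for every finite extension $k'$ of $k$.

\begin{maintheorem}[Theorems \ref{thm:visible} and \ref{thm:anabelian}, Corollary \ref{cor:homotopy}]\hfil
\begin{enumeratea}
\item The characteristic function of any constructible subset of $M_{g,n}[r]$ is the difference of the unit ranks of two lisse sheaves on $M_{g,n}[r]$.
\item Let $S \subseteq M_{g,n}[r]$ and $S' \subseteq M_{g',n'}[r']$ be smooth geometrically connected locally closed subschemes. For every equivalence $\gamma\colon \Pi_{S'} \simeq \Pi_S$ that matches points there is a universal homeomorphism $S' \to S$ over $k$ which has the same effect as $\gamma$ on the conjugacy classes of $\pi_1(S')$.
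\item If two such subschemes have the same \'etale homotopy type over $k$, their perfections are isomorphic over $k$.
\end{enumeratea}
\end{maintheorem}

In characteristic~$0$, Schmidt and Stix \cite{SS} proved statements of the same shape as (b) and (c) for subvarieties of products of hyperbolic curves, and Carlson \cite{Car} has treated hyperbolic polycurves. These results rest on maps to curves, while our subschemes are not assumed to have any. Over finite fields, the reconstruction of a curve from its $L$-functions is studied by Cornelissen \cite{Cor} and by Booher and Voloch \cite{BoVo}. We know of no earlier theorem of this kind over finite fields for moduli spaces of genus at least~$3$, and of no earlier form of~(a).

Part (a) is proved in Sections~\ref{sec:unit}--\ref{sec:constructible}. We call \emph{visible} the constructible sets that can be cut out by unit roots. In Section~\ref{sec:unit} we show that visible sets are closed under Boolean operations and under forgetting a marked point. In Section~\ref{sec:linear} we show that linear equivalence of sums of marked points is a visible condition. For this we use the $p$-ranks of cyclic covers, a tool that we take from Raynaud \cite{Ray} and Tamagawa \cite{Tam2}. In Section~\ref{sec:constructible} we conclude by Zilber's theorem that a curve is determined by its abstract Jacobian \cite{Zil}, which is also the key to \cite{BoVo}.

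Next we recover functions. Section~\ref{sec:kummer} shows that Kummer torsors are given by unit roots, and solves the unit equation when the exponents are allowed to be profinite. Part (b) follows in Section~\ref{sec:anabelian}. Here we use crystalline companions, which are due to Abe \cite{Abe} on curves and to Kedlaya \cite{Ked2} in higher dimension. The preprint \cite{Ked2} is needed only for (b) and (c).

Finally we turn to the section conjecture, which Borne and Vistoli proposed to study in arbitrary characteristic \cite[Section~9]{BV}. We do not prove it. In Section~\ref{sec:section} we consider a section of a non-isotrivial curve over a global function field that reduces to a point at almost every place. We show that it comes from a point over the perfect closure as soon as it meets one algebraic point at infinitely many places. Results in this direction over number fields require a set of places of positive density (see \cite{Sto} and \cite{Por}). Section~\ref{sec:examples} contains part (c) and some examples.

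\section{Conventions}

We fix distinct primes $p$ and $\ell$, and a place above $p$ of $\overline{\QQ} \subseteq \overline{\QQ}_\ell$, with residue field $\FF$. Finite fields will be subfields of $\FF$, and $G_k$ will be the Galois group of $\FF$ over $k$. We denote by $\hZ'$ the prime-to-$p$ completion of $\ZZ$; it acts on $\FF^*$ by exponentiation. A \emph{point} of a scheme over $\FF_p$ has values in a finite field, unless the context indicates otherwise. Lisse sheaves have coefficients in $\overline{\QQ}_\ell$, and their Frobenius eigenvalues are those of the geometric Frobenius.

A \emph{model} is a smooth separated scheme $\cY$ of finite type over $\ZZ_p$; its special fiber is denoted by $Y$. A level~$r$ structure on a curve with Jacobian $J$ is an isomorphism $(\ZZ/r)^{2g} \simeq J[r]$. We consider $M_{g,n}[r]$ as the special fiber of the corresponding moduli scheme over the Witt ring $W(k)$. An automorphism of a curve of genus $g$ with more than $2g+2$ fixed points is trivial, so for $m > 2g+2$ the moduli stack $\cM_{g,m}$ over $\ZZ_p$ is also a model.

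Isomorphism classes of objects of $\Pi_S(k')$ correspond to sections of $\pi_1(S_{k'}) \to G_{k'}$ up to geometric conjugacy \cite[Section~9]{BV}. An equivalence of fundamental gerbes gives an isomorphism of fundamental groups over $G_k$.

\section{The ring of unit roots}\label{sec:unit}

Let $Y$ be a smooth variety over a finite field. We say that a lisse sheaf $V$ on $Y$ is \emph{integral} if its Frobenius eigenvalues are algebraic integers. By \cite{Del}, the characteristic polynomials of Frobenius then have their coefficients in one number field. For each point $y$ of $Y$ we set
\[
u_V(y) = \sum_a\, [\overline{a}] \in \ZZ[\FF^*],
\]
where $a$ ranges, with multiplicity, over the eigenvalues at $y$ whose reduction $\overline{a} \in \FF$ is not zero. For $\xi = \sum n_a[a] \in \ZZ[\FF^*]$ we set
\[
\rk \xi = \sum n_a, \qquad \det \xi = \prod a^{n_a}, \qquad P(\xi, t) = \prod (1-at)^{n_a}.
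\]
The rational function $P(\xi,t)$ determines $\xi$, and has degree $\rk\xi$. The unit rank of $V$ is $\rk u_V$.

\begin{proposition}\label{prop:companions}
Let $\alpha = u_V - u_{V'}$, where $V$ and $V'$ are integral sheaves on a smooth connected variety $Y$. Then the level sets of $\rk\alpha$ are constructible. Furthermore, on some dense open subset $U$, the function $\det\alpha$ is given by the values at Frobenius elements of a continuous character $\pi_1(U) \to \FF^*$.
\end{proposition}

\begin{proof}
We may assume that $V' = 0$. There is an overconvergent $F$-isocrystal on $Y$ with the same characteristic polynomials as $V$, by \cite{Abe} if $Y$ is a curve and by \cite{Ked2} in general. Its Newton polygon is semicontinuous. On the open set where the polygon is constant, the part of slope~$0$ corresponds to a continuous $p$-adic representation of the fundamental group (see \cite{Ked1} for these facts). We take the reduction of its determinant.
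\end{proof}

\begin{definition}
Let $\cY$ be a model. We denote by $R(\cY)$ the ring of functions $u_V - u_{V'}$ on the points of $Y$, where $V$ and $V'$ are lisse sheaves on $\cY$ that are integral on $Y$. A constructible subset $Z \subseteq Y$ is \emph{visible} if its characteristic function $1_Z$ lies in $R(\cY)$.
\end{definition}

Visible sets form a Boolean algebra, and are preserved by pullback along morphisms of models. A constructible set is determined by its closed points, so nothing is lost by working with finite fields.

\begin{lemma}\label{lem:level}
If $\alpha \in R(\cY)$, the characteristic function of each level set of $\rk\alpha$ lies in $R(\cY)$.
\end{lemma}

\begin{proof}
The map $V \mapsto u_V$ commutes with exterior powers, so $R(\cY)$ is closed under the $\lambda$-operations of $\ZZ[\FF^*]$, and hence under the Adams operations $[a] \mapsto [a^m]$. The eigenvalues occurring in $\alpha$ have bounded degree over $\QQ$, so their reductions lie in one finite field. A suitable Adams operation therefore sends $\alpha$ to the integer-valued function $\rk\alpha$. Choose an integer $c$ with $\rk\alpha + c \geq 0$. The $\lambda$-operations give $\binom{\rk\alpha+c}{j} \in R(\cY)$ for all $j$. Since $\rk\alpha$ is bounded, any integer-valued function of $\rk \alpha$ is an integral combination of these binomials.
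\end{proof}

We call a morphism of models \emph{elementary} if it is either finite and \'etale, or the complement of finitely many disjoint sections in a smooth proper family of geometrically connected curves. A \emph{tower} is a composite of elementary morphisms.

\begin{proposition}\label{prop:push}
Let $f\colon \cY' \to \cY$ be a tower, and $\alpha \in R(\cY')$. There is an element $f_!\alpha \in R(\cY)$ such that for every point $y$ of $Y$
\[
P\bigl(f_!\alpha(y), t\bigr) = \prod_{y'} P\bigl(\alpha(y'), t^{\deg y'}\bigr),
\]
where $y'$ ranges over the closed points of the fiber $Y'_y$, and degrees are taken over the field of $y$.
\end{proposition}

\begin{proof}
We may assume that $f$ is elementary and $\alpha = u_V$. The generic points of $\cY$ have characteristic~$0$, so $V$ is tame along the missing sections, and the sheaves $\mathrm{R}^if_!V$ are lisse \cite[4.7.1]{Kat}. They are integral on $Y$ by \cite[XXI, 5.2.2]{SGA7}. Let $f_!\alpha$ be the alternating sum of their unit root functions. The formula is then the reduction of Grothendieck's formula for the $L$-function of $V$ on $Y'_y$.
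\end{proof}

\begin{corollary}\label{cor:image}
Let $f\colon \cY' \to \cY$ be a tower, and let $Z \subseteq Y'$ be visible. Then $f(Z)$ is visible in each of the following cases.
\begin{enumeratea}
\item The fibers of $Z \to Y$ are finite.
\item Each family of curves in the tower has at least two sections removed.
\end{enumeratea}
\end{corollary}

\begin{proof}
The function $P(f_!1_Z(y),t)$ is the reduction of the inverse of the zeta function of $Z_y$. If $Z_y$ is finite, its degree is the number of geometric points of $Z_y$. So (a) follows from Lemma~\ref{lem:level}.

For (b) we may assume that $f$ is a family of curves. If $Z_y$ is infinite, it is the complement of $m \geq 2$ geometric points in a smooth proper curve, and the degree is at most $1-m < 0$. So in all cases $Z_y$ is empty if and only if $\rk f_!1_Z(y) = 0$.
\end{proof}

\section{Linear equivalence}\label{sec:linear}

Let $X \to \cY$ be a smooth proper family of curves of genus $g \geq 2$ over a model, with at least two disjoint marked sections. Let $A$ and $B$ be disjoint divisors, each the sum of $a$ distinct marked sections.

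\begin{proposition}\label{prop:linear}
Let $N$ be prime to $p$, and let $\cY_N \to \cY$ be the finite \'etale cover parametrizing classes $\Theta \in \pic^0$ with $\Theta^{\otimes N} \simeq \cO(A-B)$. The locus in $Y_N$ where $\Theta$ is trivial is visible. In particular, the locus in $Y$ where $A$ and $B$ are linearly equivalent is visible.
\end{proposition}

We need two lemmas. For the first one, let $X$ be a single curve over $\FF$, with canonical sheaf $\omega$ and absolute Frobenius $F$. Let $\cB$ be the kernel of the Cartier operator $F_*\omega \to \omega$, that is, the sheaf of locally exact forms. It has rank $p-1$ and Euler characteristic~$0$. For a line bundle $L$ we set
\[
\Lambda(L) = \HH^0(\cB\otimes L) \subseteq \HH^0(\omega\otimes L^p).
\]
Suppose that $\deg L = d > 0$, and that $E$ is an effective divisor of degree $(p-1)d$. We call the pair $(L,E)$ \emph{ordinary} if the map
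\[
\HH^1(L^{-1}) \xrightarrow{F} \HH^1(L^{-p}) \longrightarrow \HH^1\bigl(L^{-p}(E)\bigr)
\]
is bijective. Source and target have dimension $g-1+d$. So, by Serre duality, $(L,E)$ is ordinary if and only if no nonzero element of $\Lambda(L)$ vanishes on $E$. This is an open condition on $(L,E)$.

\begin{lemma}\label{lem:ordinary}
Let $T \subseteq X$ be finite, and assume that $d$ is large.
\begin{enumeratea}
\item If $A$ is a reduced divisor disjoint from $E$, then $(L(A), E+(p-1)A)$ is ordinary if and only if $(L,E)$ is.
\item For every $L$ and general $E$, the pair $(L,E)$ is ordinary.
\item If $L$ and $L'$ have degree $d$ and are not isomorphic, there is a reduced $E$, disjoint from $T$, such that $(L',E)$ is ordinary and $(L,E)$ is not.
\end{enumeratea}
\end{lemma}

Here ``large'' means that $\HH^1(\cB\otimes L)=0$ whenever $\deg L \geq d-2$. This can be achieved uniformly in a family, by Serre vanishing.

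\begin{proof}
Part (a) holds because a locally exact form has no simple poles. Part (b) holds because $\Lambda(L)$ has dimension $(p-1)d$, and general points impose independent conditions on it.

For (c), set $\epsilon = 1$ if $p > 2$, and $\epsilon = 2$ if $p=2$. All zeros of exact forms have order divisible by $\epsilon$. At each point with local parameter $t$, the forms $dt$ and $t^\epsilon dt$ are exact, and $\Lambda(L)$ surjects onto $\cB\otimes L$ modulo the square of the maximal ideal. So vanishing at the point is one condition on $\Lambda(L)$, and vanishing to order greater than $\epsilon$ is two conditions. Hence a general $\eta \in \Lambda(L)$ has divisor $\epsilon Z$, with $Z$ reduced and disjoint from $T$. Notice that $\deg Z = (2g-2+pd)/\epsilon \geq (p-1)d$.

For $E \leq Z$ the pair $(L,E)$ is not ordinary. If (c) fails, the same holds for $(L',E)$. Then the points of $Z$ impose fewer than $(p-1)d$ conditions on $\Lambda(L')$, so some nonzero $\eta' \in \Lambda(L')$ vanishes on $Z$. For reasons of degree, $\eta$ and $\eta'$ have the same divisor. It follows that $L^p \simeq L'^p$. Fix such an isomorphism; then a general element of $\Lambda(L)$ lies in $\Lambda(L')$, so $\Lambda(L) = \Lambda(L')$. These spaces generate the subsheaves $\cB\otimes L$ and $\cB\otimes L'$ of $F_*(\omega\otimes L^p)$. The quotients $\omega\otimes L$ and $\omega\otimes L'$ are therefore isomorphic, which is a contradiction.
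\end{proof}

Now let $q = p^e$. Consider effective divisors $D_0$, \dots,~$D_{e-1}$ of degree $(p-1)d$, and a line bundle $L$ with
\[
L^{q-1} \simeq \cO(D), \qquad\text{where } D = \sum_i p^{e-1-i}D_i.
\]
Set $L_0 = L$ and $L_{i+1} = L_i^p(-D_i)$. The condition on $L$ says that $L_e \simeq L_0$. We call these data a \emph{cycle}, and we say that the cycle is \emph{ordinary} if all the pairs $(L_i,D_i)$ are.

\begin{lemma}\label{lem:cycle}
Let $\cW$ be a model over $W(\FF_q)$, with a smooth proper family of curves carrying a cycle whose divisors are supported on disjoint sections. The locus in the special fiber of $\cW$ where the cycle is ordinary is visible.
\end{lemma}

\begin{proof}
Let $s$ be the section of $L^{q-1}$ with divisor $D$. On the complement of $D$, the solutions $w \in L^{-1}$ of $sw^{q-1}=1$ form a torsor under $\mu_{q-1} = \FF_q^*$. Let $\overline{\cL}$ be the associated $\FF_q$-local system of rank~$1$, and $\cL$ its Teichm\"uller lift. Denote by $j$ the embedding of the complement of $D$, and by $f$ its projection to $\cW$.

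On a geometric fiber in characteristic $p$, set $\Phi(w) = sw^q$. We have an exact sequence of \'etale sheaves
\[
0 \longrightarrow j_!\overline{\cL} \longrightarrow L^{-1} \xrightarrow{\Phi-1} L^{-1} \longrightarrow 0.
\]
So the cohomology of $j_!\overline{\cL}$ is concentrated in degree~$1$, and its dimension is the stable rank of $\Phi$ on $\HH^1(L^{-1})$. By the trace formula modulo $p$ \cite[Fonctions $L$ mod $\ell^n$ et modulo $p$]{SGA4h}, this dimension is $-\rk f_!u_{\cL}$. Up to a scalar, $\Phi$ is the composite of the maps $\HH^1(L_i^{-1}) \to \HH^1(L_{i+1}^{-1})$. Thus the cycle is ordinary exactly where $\rk f_!u_{\cL} = -(g-1+d)$, and Lemma~\ref{lem:level} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Corollary~\ref{cor:image} the second statement follows from the first, and we may replace $N$ by a multiple. So we assume that $N = (q-1)/(p-1)$, where $q = p^e$ and $e \geq 3$. Fix $d$ with $d-a$ sufficiently large.

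Let $\cW \to \cY_N \otimes W(\FF_q)$ be the tower parametrizing the following data. First, additional distinct marked points, grouped into divisors $E_0$, \dots,~$E_{e-2}$ of degree $(p-1)d$ and a divisor $E_{e-1}$ of degree $(p-1)(d-a)$, with one more point along which we rigidify all line bundles. Second, a line bundle $L$ with
\[
L^{q-1} \simeq \cO\Bigl(\sum_i p^{e-1-i}E_i + (p-1)B\Bigr).
\]
Set $L' = L \otimes \Theta$. On $\cW$ we have two cycles,
\begin{align*}
\mathfrak{c} &= \bigl(L;\ E_0, \dots, E_{e-2},\ E_{e-1}+(p-1)B\bigr),\\
\mathfrak{c}' &= \bigl(L';\ E_0, \dots, E_{e-2},\ E_{e-1}+(p-1)A\bigr).
\end{align*}
The locus where $\mathfrak{c}'$ is ordinary and $\mathfrak{c}$ is not is visible, by Lemma~\ref{lem:cycle}. By Corollary~\ref{cor:image}, it is enough to show that its image in $Y_N$ is the locus where $\Theta$ is not trivial. We work on a fiber over $\FF$.

If $\Theta$ is trivial, then $L_i \simeq L'_i$ and $L_{e-1}(-B) \simeq L'_{e-1}(-A)$. By Lemma~\ref{lem:ordinary}(a), one cycle is ordinary if and only if the other is.

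Suppose that $\Theta$ is not trivial. Consider the pairs $(Q,E)$ in $\pic^d \times \sym^{(p-1)(d-a)}X$ such that $E$ is reduced and avoids the marked points, and $(Q(-A),E)$ is ordinary. They form a dense open set $U$. The map
\[
(Q,E) \longmapsto \bigl(Q,\ Q^p(-E-(p-1)A)\bigr) \in \pic^d\times\pic^d
\]
is surjective, and its fibers are complete linear systems without base points. So we can choose $L'$ in such a way that $(Q,L')$ is in the image of $U$ for general $Q$.

By Lemma~\ref{lem:ordinary}(c), choose $E_0$ such that $(L',E_0)$ is ordinary and $(L'\otimes\Theta^{-1},E_0)$ is not. Then choose $E_1$, \dots,~$E_{e-2}$ general, one after the other. The pairs $(L'_i,E_i)$ are ordinary for $i \leq e-2$. Since $e \geq 3$, the bundle $L'_{e-1}$ is general. So there is a divisor $E_{e-1}$ with $(L'_{e-1},E_{e-1}) \in U$ and $L'_e \simeq L'$. By moving $E_{e-1}$ in its linear system we make it disjoint from the other $E_i$. Then $\mathfrak{c}'$ is ordinary and $\mathfrak{c}$ is not.
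\end{proof}

\section{Constructible subsets of the moduli space}\label{sec:constructible}

We can now prove part (a) of the main theorem, in a slightly stronger form.

\begin{theorem}\label{thm:visible}
Over any finite field $k$, every constructible subset of $M_{g,n}[r]$ is visible.
\end{theorem}

We will use Zilber's theorem (\cite{Zil}; see also \cite[Fact~1.2]{CH}), which reads as follows. Let $X$ and $X'$ be smooth projective curves of genus at least $2$ over an algebraically closed field $\Omega$, embedded in their Jacobians $J$ and $J'$ by means of base points. Then a group isomorphism $J(\Omega) \simeq J'(\Omega)$ carrying $X(\Omega)$ onto $X'(\Omega)$ is the composite of the map induced by an automorphism of $\Omega$ with a bijective isogeny.

A bijective morphism of smooth projective curves is a power of Frobenius followed by an isomorphism. So the resulting bijection $X(\Omega) \to X'(\Omega)$ is induced by an automorphism of $\Omega$ followed by an isomorphism of curves.

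\begin{lemma}\label{lem:separate}
For $m > 2g+2$, every constructible subset of $M_{g,m}$ over $\FF_p$ is visible.
\end{lemma}

\begin{proof}
By compactness of the constructible topology, it is enough to show that visible sets separate the points of the scheme $M_{g,m}$, closed or not. Let $\Omega$ be an algebraically closed field of countably infinite transcendence degree over $\FF_p$. Call two pointed curves $(X,\mathbf{x})$ and $(X',\mathbf{x}')$ over $\Omega$ \emph{similar} if they belong to the same visible sets. We have to show that similar curves define the same point of the scheme $M_{g,m}$.

We claim that for every $y \in X(\Omega)\smallsetminus\mathbf{x}$ there is a $y' \in X'(\Omega) \smallsetminus \mathbf{x}'$ such that $(X,\mathbf{x},y)$ and $(X',\mathbf{x}',y')$ are similar. Let $Z \subseteq M_{g,m+1}$ be a visible set containing $(X,\mathbf{x},y)$. Its image in $M_{g,m}$ is visible by Corollary~\ref{cor:image}, so the fiber of $Z$ over $(X',\mathbf{x}')$ is not empty. As $Z$ varies, these fibers form a family of constructible subsets of $X'$, closed under finite intersections, and all defined over one finitely generated subfield of $\Omega$. If one of them is finite, they have a common point. Otherwise they all contain any point that is transcendental over that subfield. This proves the claim.

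Now enumerate $X(\Omega)$ and $X'(\Omega)$, and apply the claim alternately on the two sides. We obtain a bijection $\beta\colon X(\Omega) \to X'(\Omega)$, sending $\mathbf{x}$ to $\mathbf{x}'$, under which arbitrarily long initial tuples are similar. By Proposition~\ref{prop:linear}, a divisor with multiplicities $\pm1$ is principal if and only if its image under $\beta$ is.

Such divisors generate all principal divisors. Indeed, for each point $x$ there is a linear equivalence $x + B \sim A$ with $A$ and $B$ reduced, disjoint, and avoiding any given finite set. Using these relations we can replace any divisor by one with multiplicities $\pm1$. So $\beta$ induces an isomorphism of Jacobians preserving the curves. By Zilber's theorem, $(X',\mathbf{x}')$ is isomorphic to the conjugate of $(X,\mathbf{x})$ by an automorphism of $\Omega$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:visible}]
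Let $\cY' \to \cY$ be a surjective tower. By noetherian induction, each constructible subset of $Y$ is the image of a constructible subset of $Y'$ with finite fibers. So, by Corollary~\ref{cor:image}, the statement for $\cY'$ implies the statement for $\cY$.

In particular we may raise the level, and assume that $k \subseteq \FF_p(\mu_r)$. Because of the Weil pairing, the moduli scheme over $W(k)$ is then a disjoint union of copies of the one over $\ZZ_p$. So we may assume that $k = \FF_p$. We may also assume that $n > 2g+2$.

Let $X$ be the universal curve, with sections $x_1$, \dots,~$x_n$. Let $X' \to X$ be the pullback of multiplication by $r$ along the map $x \mapsto x - x_1$ to the Jacobian. The level structure makes it a Galois cover with group $G = (\ZZ/r)^{2g}$; call $g'$ its genus. Let $x_1'$ be the lifting of $x_1$ given by the origin, and let $\cY$ be the finite \'etale cover of the moduli scheme parametrizing liftings $x_2'$, \dots,~$x_n'$ of the other sections. Set $m = n|G|$, so that $m > 2g'+2$. The sections $hx'_i$, for $h \in G$, define a morphism $\cY \to \cM_{g',m}$.

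This morphism is injective on geometric points. In fact, an isomorphism between two such $m$-pointed curves commutes with $G$ on the marked points, hence everywhere. So it descends to an isomorphism of $n$-pointed curves preserving the level structure. Since it preserves $x'_1$, it is the canonical lifting of the latter.

Thus every constructible subset of $Y$ is the inverse image of a constructible subset of $M_{g',m}$, and we conclude by Lemma~\ref{lem:separate}.
\end{proof}

\section{Kummer torsors and the unit equation}\label{sec:kummer}

Let $k'$ be a field with $q'$ elements, and let $\lambda$ be a unit on a $k'$-scheme. The torsor $w^{q'-1} = \lambda$ corresponds to a character with values in $k'^*$. With a suitable choice of sign, its value at the Frobenius of a $k''$-point $x$ is the norm $\mathrm{N}_{k''/k'}\lambda(x)$.

\begin{proposition}\label{prop:kummer}
Let $S \subseteq M_{g,n}[r]$ be an integral locally closed subscheme, and let $\lambda \in k(S)$ be different from $0$ and $1$. There are a dense open subset $U \subseteq S$, on which $\lambda$ is a unit, and an integer $b \geq 1$ with the following property. For every finite extension $k'$ of $k$, there is an element $\alpha$ of the ring $R$ of the moduli scheme over $W(k')$ such that
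\[
\det\alpha(x) = \mathrm{N}_{k''/k'}\lambda(x)^b
\]
for all finite extensions $k''$ of $k'$ and all $x \in U(k'')$.
\end{proposition}

\begin{proof}
On the curve over the separable closure of $k(S)$, choose a nonconstant function $h$ with divisor $A-B$, where $A$ and $B$ are reduced and avoid the marked points. Choose a general point $y_2$, and a point $y_1$ with $h(y_1) = \lambda h(y_2)$. Let $\cY$ be the moduli scheme in which the points of $A$ and $B$, $y_1$ and $y_2$ are also marked. Spreading out, we get a locally closed subscheme $T \subseteq Y$ that is finite and \'etale, of some degree $b$, over a dense open subset $U \subseteq S$. Shrinking $U$, we may assume that at each point of $T$ the divisor $A-B$ is that of a function $h$ with $h(y_1)/h(y_2) = \lambda$.

Now base change to $W(k')$, and consider the cover $\cY_{q'-1}$ of Proposition~\ref{prop:linear}. The locus $T'$ over $T$ where $\Theta$ is trivial maps isomorphically onto $T$. It is visible, by that Proposition and Theorem~\ref{thm:visible}.

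Rigidify $\Theta$ and the isomorphism $\Theta^{\otimes (q'-1)} \simeq \cO(A-B)$ along $y_2$. The roots of the canonical section of $\cO(A-B)$ at $y_1$ form a $\mu_{q'-1}$-torsor on $\cY_{q'-1}$, whose restriction to $T'$ is $w^{q'-1} = \lambda$. So there is a sheaf $\cL$ of rank~$1$ and finite order such that $u_{\cL}(y) = [\mathrm{N}_{k''/k'}\lambda(y)]$ for $y \in T'(k'')$.

Let $\alpha$ be the pushforward of $1_{T'}(u_{\cL}-1)$ along the tower. Take $x \in U(k'')$, and set $c = \mathrm{N}_{k''/k'}\lambda(x)$. A closed point of degree $j$ of $T'_x$ contributes the factor $(1-c^jt^j)/(1-t^j)$ to $P(\alpha(x),t)$, hence the factor $c^j$ to $\det\alpha(x)$. The degrees $j$ add up to $b$.
\end{proof}

For the rest of this section, $U$ is a smooth geometrically connected quasi-projective variety of dimension $d \geq 1$ over $k$. We fix a normal projective compactification of $U$, and units $u_1$, \dots,~$u_\rho$ forming a basis of $\cO(U_\FF)^*/\FF^*$. Enlarging $k$, we assume that they are defined over $k$. A \emph{monomial} is a function $U(\FF) \to \FF^*$ of the form
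\[
c\,u^e = c\prod_j u_j^{e_j}, \qquad c \in \FF^*, \quad e \in (\hZ')^\rho.
\]
By Chebotarev's theorem for Kummer covers, the function determines $e$.

\begin{lemma}\label{lem:monomial}
Let $\theta\colon U(\FF) \to \FF^*$ be $G_k$-equivariant. Suppose that for every finite extension $k'$ of $k$ there is a $\mu_{q'-1}$-torsor on $U_{k'}$ whose fiber over each point $x$ is the torsor $w^{q'-1} = \theta(x)$. Then $\theta$ is a monomial.
\end{lemma}

\begin{proof}
By Chebotarev's theorem the classes of these torsors are unique. Hence they are Galois invariant, and compatible as $k'$ grows. Their images in $\pic U_\FF$ therefore define an element of the Tate module of $(\pic U_\FF)^{G_k}$. The group $\pic U_\FF$ is a quotient of the class group of the compactification by a finitely generated subgroup. So it is an extension of a finitely generated group by the quotient of the $\FF$-points of an abelian variety by a finite subgroup. Its Galois invariants have finite torsion, and the element is $0$.

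Since the $u_j$ are defined over $k$, the map $\pic U_{k'} \to \pic U_\FF$ is injective. So each torsor is the Kummer torsor of a unit, which agrees with $\theta$ on $U(k')$. The exponents of these units modulo $q'-1$ define an element $e \in (\hZ')^\rho$. Then $\theta/u^e$ is constant on each $U(k')$, hence constant.
\end{proof}

\begin{proposition}\label{prop:unit-equation}
Let $\theta\colon U(\FF) \to \FF\smallsetminus\{0,1\}$ be a function with no Zariski dense fiber. Suppose that $\theta^b$ and $(1-\theta)^b$ are monomials for some $b \geq 1$. Then there are an automorphism $\sigma$ of $\FF$ and a nonconstant $h \in \FF(U)$ such that $\theta = \sigma\circ h$ on a dense open subset.
\end{proposition}

\begin{proof}
Replacing $b$ by a multiple, we write $\theta^b = u^e$ and $(1-\theta)^b = u^{e'}$. The \emph{height} of a rational function is the degree of its polar divisor on the compactification; it is subadditive under sums, products and quotients. Let $\FF_q \supseteq k$ be a large finite field, and call a subset of $U(\FF_q)$ \emph{large} if it has at least $q^d/(2b^2)$ elements. We have $\#U(\FF_q) \sim q^d$, while a nonzero function of height $H$ has $O(Hq^{d-1})$ zeros in $U(\FF_q)$. So there is a $\delta>0$, independent of $q$, such that two functions of height at most $\delta q$ that agree on a large set are equal.

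First we show that, given $\epsilon>0$, for all large $q$ there are an integer $i \geq 0$ and a function $H_q \in \FF(U)$ of height at most $\epsilon q$ that agrees with $\theta^{p^i}$ on a large set. Represent each vector $p^i(e,e')$ modulo $q-1$ by an integer vector with entries in $[0,q-1)$. By the pigeonhole principle, there are $i<j$, bounded in terms of $\epsilon$, for which these representatives are congruent modulo $b$ and differ by an arbitrarily small multiple of $q$. So
\[
(p^j-p^i)(e,e') \equiv b(a,a') \pmod{q-1},
\]
where $u^a$ and $u^{a'}$ have height at most $\epsilon q/3$. Set $y = \theta^{p^i}$ and $Q = p^{j-i}$. There are $b$-th roots of unity $\zeta$ and $\zeta'$ such that, with $A = \zeta u^a$ and $B = \zeta' u^{a'}$,
\[
y^{Q-1} = A \quad\text{and}\quad (1-y)^{Q-1} = B
\]
on a proportion at least $1/b^2$ of $U(\FF_q)$. At these points
\[
1 = y^Q + (1-y)^Q = Ay + B(1-y).
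\]
Where $A = B$ we get $y^{Q-1}=1$. This confines the point to finitely many fibers of $\theta$, independent of $q$, so it happens at $O(q^{d-1})$ points. At the others $y$ agrees with $H_q = (1-B)/(A-B)$, as required.

By Dirichlet's approximation theorem there is an $m_0$, independent of $q$, $i$ and $\epsilon$, with the following property. For some $m$ with $1 \leq m \leq m_0$ we have
\[
mp^i(e,e') \equiv (c,c') \pmod{q-1},
\]
where $u^c$ and $u^{c'}$ have height at most $\delta q$. Take $\epsilon = \delta/(bm_0)$. The equalities
\[
H_q^{bm} = u^c \quad\text{and}\quad (1-H_q)^{bm} = u^{c'}
\]
hold on a large set, hence identically. So $H_q$ and $1-H_q$ are units. For large $q$ they are not constant, since otherwise $\theta$ would equal a root of unity of bounded order on a large set.

Write $H_q = h^{p^t}$ with $dh \neq 0$. There are only finitely many possibilities for $h$, by the usual argument for the unit equation (compare \cite{Vol}). Namely, the forms $\omega = d\log h$ and $\omega' = d\log(1-h)$ lie in the finite group generated by the $d\log u_j$, they are distinct, and $h(\omega'-\omega) = \omega'$. If $w$ and $w'$ are the exponents of $h$ and $1-h$, we have $(c,c') = bmp^t(w,w')$. Hence
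\[
m_0!\,\bigl((e,e') - bp^{t-i}(w,w')\bigr) \equiv 0 \pmod{q-1}.
\]

Let $q = p^{\nu!}$, and pass to a subsequence of the $\nu$ along which $h$ is fixed and $t-i$ converges to some $\tau \in \hZ$. Since $\hZ'$ is torsion free, $(e,e') = bp^\tau(w,w')$. Let $\sigma$ be the automorphism $x \mapsto x^{p^\tau}$. Then at each point we have $\theta = \zeta\,\sigma(h)$ and $1-\theta = \zeta'(1-\sigma(h))$, with $(\zeta,\zeta')$ in a fixed finite set. Unless $\zeta=\zeta'=1$, these equations determine the value of $h$. So $\theta = \sigma\circ h$ outside finitely many fibers of $h$.
\end{proof}

\section{The anabelian theorem}\label{sec:anabelian}

\begin{theorem}\label{thm:anabelian}
Let $S \subseteq M = M_{g,n}[r]$ and $S' \subseteq M' = M_{g',n'}[r']$ be smooth geometrically connected locally closed subschemes, and let $\gamma\colon \Pi_{S'} \simeq \Pi_S$ be an equivalence that matches points. Then there is a universal homeomorphism $f\colon S' \to S$ over $k$ such that $\gamma(\tau)$ and $f_*(\tau)$ are conjugate for every $\tau \in \pi_1(S')$.
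\end{theorem}

We start with a lemma on degenerations.

\begin{lemma}\label{lem:extend}
Let $C$ be a smooth projective connected curve over $k$ with a rational map to $M$, and let $c \in C$ be a closed point. Suppose that an element of the decomposition group at $c$, of positive integral degree, maps to a conjugate of a positive power of the Frobenius at a closed point $x \in M$. Then the map is defined at $c$, and sends $c$ to $x$.
\end{lemma}

\begin{proof}
If the map is defined at $c$, every integral sheaf has the same unit rank at $x$ and at the image of $c$. We conclude by applying Theorem~\ref{thm:visible} to $\{x\}$.

Otherwise the stable reduction at $c$ of the pointed curve is singular. If its dual graph is a tree, choose two leaves. Each has positive genus or at least two marked points, so it has a connected cyclic cover of degree $\ell$ ramified only at marked points. Extending these covers trivially over the other components, we get a cover whose dual graph has a loop. So in any case the generic fiber has a cyclic cover of degree $1$ or $\ell$, ramified only at marked points, whose reduction has a loop. On the first cohomology of this cover, a power of the given element has $1$ as an eigenvalue.

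This is a property of the conjugacy class of the element, as it can be read off from its outer action on the pro-$\ell$ fundamental group of the punctured fiber, with its inertia subgroups. By the Riemann hypothesis for curves, powers of the Frobenius at $x$ do not have it.
\end{proof}

Let us prove Theorem~\ref{thm:anabelian}. By Theorem~\ref{thm:visible}, applied over $k'$ to single points, $S(k')$ and $S'(k')$ inject into the sets of isomorphism classes of objects of their gerbes. So $\gamma$ induces a $G_k$-equivariant bijection
\[
\phi\colon S'(\FF) \longrightarrow S(\FF).
\]
An integral sheaf $V$ on $M_{k'}$ gives, through $\gamma$, an integral sheaf on $S'_{k'}$ with unit root function $u_V\circ\phi$. By Theorem~\ref{thm:visible} and Proposition~\ref{prop:companions}, $\phi^{-1}$ carries constructible sets to constructible sets. By symmetry, so does $\phi$.

By the Lang--Weil estimates, $\phi$ preserves their dimensions; we may assume that $\dim S>0$. Furthermore, $\phi$ carries an integral curve in $S'_{k'}$ to an integral curve in $S_{k'}$, up to finite sets. Indeed, up to finite sets these are the infinite constructible sets all of whose constructible subsets are finite or cofinite.

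\begin{lemma}\label{lem:function}
For every nonconstant $\lambda \in \FF(S)$ there are an automorphism $\sigma_\lambda$ of $\FF$ and a nonconstant $h_\lambda \in \FF(S')$ such that $\lambda\circ\phi = \sigma_\lambda\circ h_\lambda$ on a dense open subset.
\end{lemma}

\begin{proof}
We may enlarge $k$ and assume that $\lambda \in k(S)$. Take $U$ and $b$ as in Proposition~\ref{prop:kummer}, and a dense open subset $U' \subseteq \phi^{-1}(U)$. It is enough to show that $(\lambda\circ\phi)^b$ is a monomial on $U'$. For then the same applies to $1-\lambda$, and we can use Proposition~\ref{prop:unit-equation}.

Fix $k'$, and let $\chi$ be the character of the torsor $w^{q'-1}=\lambda^b$ on $U_{k'}$. By Propositions~\ref{prop:kummer} and~\ref{prop:companions}, there are a dense open subset $U'' \subseteq U'_{k'}$ and a character $\psi$ of $\pi_1(U'')$ with $\psi = \chi\circ\phi$ at the points of $U''$. The set $U''$ depends on $k'$. To apply Lemma~\ref{lem:monomial} we must show that $\psi$ extends to $U'_{k'}$, and that the equality holds there.

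Let $x'$ be a closed point of $U'_{k'}$, and set $x = \phi(x')$. Take an integral curve in $S'_{k'}$ that passes through $x'$, is smooth there, and meets $U''$. Let $C'$ be its smooth projective model, and $C$ that of the corresponding curve in $S_{k'}$. We lift $\chi$ and $\psi$ to complex characters, using the same embedding of $k'^*$. For every representation $\rho$ with finite image of $\pi = \pi_1(S'_{k'}) \simeq \pi_1(S_{k'})$, we claim that there is an equality of Artin $L$-functions
\begin{equation}\label{eq:L}
L(C', \rho\otimes\psi, t) = L(C, \rho\otimes\chi, t).
\end{equation}
The two sides differ by finitely many Euler factors, so their quotient has all its zeros and poles on $|t|=1$. By the Riemann hypothesis, neither side has zeros on this circle. Their poles on it come from $\HH^0$. Since $\HH^2 \simeq \HH^0(-1)$, these are determined by the poles on $|t|=1/q'$, which are the same for the two sides. So the quotient is $1$.

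Let $k''$ be the residue field of $x$. From \eqref{eq:L} we get
\[
\sum_{c \in C'(k'')} \int_{F_cI_c} \psi\,\tr\rho \;=\; \sum_{c \in C(k'')} \int_{F_cI_c} \chi\,\tr\rho,
\]
where $F_cI_c$ is the Frobenius coset of the inertia group at $c$, with its invariant probability measure. As $\rho$ varies, this is an equality of complex measures on the space of conjugacy classes of $\pi$. Let us compare their masses at the Frobenius class of $x$. By Lemma~\ref{lem:extend}, only the points $c$ over $x'$ contribute on the left, and only those over $x$ on the right. There are equally many of them, as one sees by repeating the argument with trivial characters in place of $\psi$ and $\chi$. So the mean of $\psi$ over the Frobenius coset of $C'$ at $x'$ is $\chi(x)$. In other words, $\psi|_{C'}$ is unramified at $x'$, with value $\chi(x)$.

The character $\psi$ has order prime to $p$. By taking curves transversal to a divisorial component of $U'_{k'}\smallsetminus U''$, we see that $\psi$ is unramified along it. By purity of the branch locus $\psi$ extends to $U'_{k'}$, and we have shown that it has the right value at every closed point.
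\end{proof}

Next we show that the $\sigma_\lambda$ differ by integral powers of Frobenius. Take two nonconstant functions $\lambda_1$ and $\lambda_2$. Adding a constant to $\lambda_i$ only adds a constant to $h_i = h_{\lambda_i}$. So we may assume that $\lambda_3 = \lambda_1\lambda_2$ is not constant, and that, on a normal compactification of $S'$, the divisor of each of $h_1$ and $h_2$ has a component that does not occur in the other. Write $\sigma_{\lambda_i}(x) = x^{p^{\tau_i}}$, with $\tau_i \in \hZ$. Since a monomial determines its exponents,
\[
p^{\tau_3}\operatorname{div} h_3 = p^{\tau_1}\operatorname{div} h_1 + p^{\tau_2}\operatorname{div} h_2.
\]
Looking at the two components, we see that $p^{\tau_1-\tau_2}$ is rational. It is a unit of $\hZ'$, so it equals $\pm p^j$ with $j \in \ZZ$. The sign is positive, because inversion is not an automorphism of the field $\FF$.

So, if we allow $h_\lambda$ to lie in the perfect closure of $\FF(S')$, we can use one automorphism $\sigma$ for all $\lambda$. After multiplying it by a power of Frobenius, we may take $\sigma \in G_k$. Then for $\lambda \in k(S)$ the function $h_\lambda = \lambda\circ\sigma^{-1}\circ\phi$ is $G_k$-equivariant. Hence $\sigma^{-1}\circ\phi$ is generically a rational map over $k$ between the perfections. Composing with a power of the Frobenius of $S$ over $k$, we get a dominant and generically injective rational map $f\colon S' \dashrightarrow S$, which agrees with $\phi$ on the closed points of a dense open subset.

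It remains to extend $f$. Let $\overline{M}$ be a compactification of $M$, and $\Gamma \subseteq S'\times\overline{M}$ the closure of the graph of $f$. Take a closed point of $\Gamma$, with images $x' \in S'$ and $x \in \overline{M}$, and a curve in $\Gamma$ through it that meets the open set above. The Galois group of the function field of this curve has two homomorphisms to $\pi_1(S)$, given by $f$ and by $\gamma$. They take conjugate values at almost all Frobenius elements, hence at all elements. Lemma~\ref{lem:extend} now gives $x = \phi(x')$.

Thus $\Gamma \to S'$ is finite and birational, so it is an isomorphism. Therefore $f$ is a morphism $S' \to S$ that agrees with $\phi$ on all closed points. It is surjective and quasi-finite, and $k(S')$ is purely inseparable over $k(S)$. By Zariski's main theorem, $S'$ is the normalization of $S$ in $k(S')$, so $f$ is a universal homeomorphism. The statement on conjugacy classes follows from Chebotarev's theorem, and Theorem~\ref{thm:anabelian} is proved.

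\section{Sections over global function fields}\label{sec:section}

Let $K$ be the function field of a curve over $k$, and $X$ a smooth projective geometrically connected curve of genus $g \geq 2$ over $K$. Let $s$ be an object of $\Pi_X(K)$, that is, a section of $\pi_1(X) \to G_K$. If $X$ has good reduction $X_v$ at a place $v$, we say that $s$ \emph{reduces to} a rational point $x_v$ of $X_v$ when the composite
\[
G_{K_v} \xrightarrow{s} \pi_1(X_{K_v}) \longrightarrow \pi_1(X_v)
\]
is, up to geometric conjugacy, the homomorphism induced by $x_v$. Every point of $X$ over the perfect closure $K^{\mathrm{perf}}$ gives a section with a reduction at all places of good reduction.

\begin{theorem}\label{thm:section}
Suppose that $X$ is not isotrivial, and that $s$ reduces to a point $x_v$ for almost all $v$. If the closure of some closed point $z \in X$ contains $x_v$ for infinitely many $v$, then $s$ comes from a point of $X(K^{\mathrm{perf}})$.
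\end{theorem}

\begin{proof}
Let $L$ be a finite Galois extension of $K$ over which $X$ has a level~$r$ structure; we will enlarge it several times. Let $C$ be a smooth curve with function field $L$, small enough that $X$ has a smooth proper model $X_C$ and $s$ has a reduction $x_w$ at every $w \in C$. Then $s$ induces a homomorphism $\pi_1(C) \to \pi_1(X_C)$. The natural morphism $\mu\colon X_C \to M_{g,1}[r]$ is quasi-finite, because $X$ is not isotrivial.

Let $Z$ be the image under $\mu$ of the closure of $z_L$. It is visible, by Theorem~\ref{thm:visible}. Pulling back the corresponding sheaves along $s$ and applying Proposition~\ref{prop:companions} on $C$, we see that the set of $w$ with $\mu(x_w) \in Z$ is finite or cofinite. By hypothesis it is cofinite. Since $\mu^{-1}(Z)$ has dimension~$1$, after enlarging $L$ there are distinct points $z_1$, \dots,~$z_m \in X(L^{\mathrm{perf}})$ such that almost every $x_w$ is the reduction of some $z_i$.

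Choose a place $w_0$ at which the $z_i$ have distinct reductions, and enlarge the constant field so that $w_0$ is rational. By Theorem~\ref{thm:visible} over this field, there are finitely many integral sheaves $V$ whose unit ranks separate the images of these reductions. Let $\mathbf{G}$ be the Zariski closure of the image of $G_L$ acting on all the $s^*V$ and $z_i^*V$. Enlarging $L$, we may assume that $\mathbf{G}$ is connected. Let $\mathbf{G}_i \subseteq \mathbf{G}$ be the closed set on which $s^*V$ and $z_i^*V$ have the same characteristic polynomial for every $V$.

By Chebotarev's theorem the $\mathbf{G}_i$ cover $\mathbf{G}$, so we may assume that $\mathbf{G}_1 = \mathbf{G}$. For $i \neq 1$ the set $\mathbf{G}_i$ does not contain the Frobenius elements over $w_0$. So it is a proper closed subset, and the places with Frobenius in $\mathbf{G}_i$ have density~$0$. Hence $x_w$ is the reduction of $z_1$ for a set of $w$ of density~$1$. This property characterizes $z_1$, which is therefore Galois invariant and lies in $X(K^{\mathrm{perf}})$.

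Now let $X' \to X$ be a connected finite \'etale cover to which $s$ lifts. The curve $X'$ is not isotrivial: otherwise the geometric Galois closure of the cover would be constant, and so would its quotient $X$. The lifted section reduces to a point over $x_v$ for almost all $v$, so the argument above applies to it. We get a point of $X'(K^{\mathrm{perf}})$ whose image in $X$ has the same reduction as $z_1$ at infinitely many places, hence equals $z_1$.

So $z_1$ lifts to each such cover, in finitely many ways. By compactness it lifts to their limit, which means that $s$ is the section of $z_1$.
\end{proof}

\section{Examples and applications}\label{sec:examples}

The hypothesis of Theorem~\ref{thm:anabelian} is of a cohomological nature.

\begin{corollary}\label{cor:homotopy}
Let $S$ and $S'$ be as in Theorem~\ref{thm:anabelian}. An equivalence $\Pi_{S'} \simeq \Pi_S$ matches points if corresponding finite \'etale covers have the same zeta function, or if it comes from an isomorphism of \'etale homotopy types over $k$. In either case $S$ and $S'$ have isomorphic perfections over $k$.
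\end{corollary}

\begin{proof}
We use Tamagawa's argument \cite{Tam1}. Since $S(k')$ is finite, an object of $\Pi_S(k')$ comes from a point if and only if every connected finite \'etale cover of $S_{k'}$ to which it lifts has a $k'$-point. This settles the first case.

In the second case, corresponding covers have isomorphic geometric cohomology, compatibly with Frobenius (see \cite[Section~2]{SS}). By the trace formula and Poincar\'e duality, their numbers of $k'$-points differ by a factor that is a power of $\#k'$. So one has a point if and only if the other does.
\end{proof}

\begin{remark}
Pushing forward along the level structure, we get a version of Theorem~\ref{thm:visible} for the moduli stack of $n$-pointed curves over $k$: every constructible subset is the locus where two lisse sheaves on the stack have different unit ranks. This applies, for example, to the hyperelliptic locus, to the Brill--Noether loci, and to any single closed point.
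\end{remark}

\begin{examples}
Let $X_0$ be a smooth projective geometrically connected curve of genus at least $2$ over $k$, and let $\sigma \in G_k$ be an element that is not an integral power of Frobenius. The graph of $\sigma$ on $X_0(\FF)$ is not constructible. On the other hand, conjugation by a lifting of $\sigma$ to $\pi_1(X_0)$ gives a self-equivalence of $\Pi_{X_0}$ that acts on points by $\sigma$.

\begin{enumeratea}
\item The corresponding self-equivalence $(\sigma,1)$ of $\Pi_{X_0\times X_0}$ matches points, and sends the diagonal to a set that is not constructible. So the conclusions of Theorems~\ref{thm:visible} and~\ref{thm:anabelian} fail for a product of two hyperbolic curves.

\item Let $K = k(X_0)$ and $X = (X_0)_K$. Take for $\sigma$ the $\tau$-th power of Frobenius, where $\tau \in \hZ$ is nonzero and divisible by all powers of $2$. Twisting the section of the generic point by $\sigma$, we get a section that has a reduction everywhere, and that meets the generic point at every place whose degree is a power of $2$. It does not come from $X(K^{\mathrm{perf}})$. So Theorem~\ref{thm:section} fails for isotrivial curves.
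\end{enumeratea}
\end{examples}

\end{document}
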